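\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Brownian particles with logarithmic interactions, subspace arrangements, and the classification of collisions and collapse}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Brownian particles with logarithmic pair interactions can collide, and they can collapse in finite time. For identical Keller--Segel particles, Fournier and Tardy determined which collisions occur and which cluster is formed. In this work, the interactions have arbitrary signs and strengths, and the particles have arbitrary mobilities and temperatures, so that the system need not be reversible. We give a necessary and sufficient condition for collapse, and we determine all clusters that it can produce. For Keller--Segel particles with unequal masses, these are the minimal clusters of mass at least $8\pi$. At equal temperatures, we also determine all collision patterns that occur before the collapse, and the Hausdorff dimensions of their sets of times. The results hold for every weak solution, and they are particular cases of theorems on diffusions attached to subspace arrangements.
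\end{abstract}

\section{Introduction}

Brownian particles that interact through a logarithmic potential model the eigenvalues of random matrices, the charges of a planar plasma, and the cells in the Keller--Segel theory of chemotaxis; see e.g. \cite{Dyson}, \cite{MT}, \cite{HS}, \cite{FJ}.

We treat these models together, as particular cases of the system
\begin{equation}\label{system}
dX^i_t=\sqrt{\frac{\tau_i}{\gamma_i}}\,dB^i_t+\frac{1}{2\gamma_i}\sum_{j\neq i}s_{ij}\,\frac{X^i_t-X^j_t}{|X^i_t-X^j_t|^2}\,dt,\qquad 1\le i\le N.
\end{equation}
Here $N\ge2$, and the $B^i$ are independent Brownian motions in $\R^d$. The friction coefficients $\gamma_i$ and the temperatures $\tau_i$ are positive, and the couplings $s_{ij}=s_{ji}$ are \emph{any} real numbers. The initial positions are distinct. When $d=1$, the particles reflect on each other and keep the order $X^1\le\dots\le X^N$. The problem is to decide which groups of particles meet, and which group collapses when the attraction is too strong for the motion to continue.

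\smallskip
For identical attracting particles in the plane, binary and triple collisions were studied in \cite{FJ} and \cite{CP}, and the problem was solved by Fournier and Tardy \cite{FT}. They showed that the collapse produces a cluster of a deterministic size, and that it is preceded by a cascade of collisions in which only a few sizes appear. Their proof rests on reversibility and on the theory of Dirichlet forms. For unequal masses, Fatkullin and Zhelezov \cite{Fa}, \cite{ZF} related an isolated cluster to a squared Bessel process, and used this to detect collisions numerically. This relation alone does not decide the competition between a cluster and its subclusters. To our knowledge, the problem for general masses and couplings has remained open.

The main results of this paper, Theorems \ref{collapse} and \ref{collisions}, give the following answer. By a \emph{cluster} we mean a set $S\subset\{1,\dots,N\}$ with at least two elements, required to be an interval when $d=1$. Its \emph{index} is
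\begin{equation}\label{indexS}
\delta(S):=d\sum_{i\in S}\tau_i\Big(1-\frac{\gamma_i}{\gamma_S}\Big)+\sum_{\substack{i,j\in S\\ i<j}}s_{ij},\qquad\text{where }\gamma_S:=\sum_{i\in S}\gamma_i,
\end{equation}
and $S$ is \emph{critical} if $\delta(S)\le0$.
\begin{itemize}
\item If no cluster is critical, there is no collapse. Otherwise the system collapses almost surely. At that time the particles of exactly one cluster coincide, and this cluster is minimal among the critical ones. Every minimal critical cluster has positive probability.
\item Suppose that all $\tau_i=1$. Disjoint clusters $S_1,\dots,S_k$ can be the colliding groups at one instant before the collapse if and only if none of them contains a critical cluster and $\sum_l\delta(S_l)<2$. When nonempty, the set of such instants has Hausdorff dimension $1-\frac12\sum_l\delta(S_l)$.
\end{itemize}
We also prove that, at equal temperatures, every collision is preceded by infinitely many collisions of each permitted finer type.

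\smallskip
Several other cases have been considered before. On the line, repelling particles have no multiple collisions \cite{CL}, and the dimension of their collision times was computed in \cite{HA}. See \cite{Ma} and the survey \cite{AHMM} for root systems and variable coefficients, and \cite{AS} for infinitely many particles. For planar charges $\pm1$ that are removed when they meet, van Meurs and Tardy \cite{MT} showed that each collision involves one pair of opposite charges.

Our proofs use neither an invariant measure nor uniqueness in law. We work with a martingale problem whose test functions cancel the singular drift, in the spirit of the treatment of corners by Varadhan and Williams \cite{VW}. The main step is a lower bound for hitting probabilities that stays uniform when the starting point approaches the collision set. It is proved by induction on the strata of this set, and then applied at every scale.

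\smallskip
In Section \ref{prelim}, we introduce the diffusion attached to a subspace arrangement. Section \ref{main} contains the theorems and their proofs; the construction of a solution is independent of the rest and is placed at the end of that section. In Section \ref{applications}, we recover the classification of \cite{FT} and treat unequal masses, several species and signed charges. Section \ref{extension} extends the results to rotational and external forces.

\section{Preliminaries}\label{prelim}

Throughout, $V$ is a finite-dimensional Euclidean space. For a linear subspace $W$, we denote by $P_W$ and $Q_W$ the orthogonal projections onto $W$ and $W^\perp$, and we put $r_W(x):=|Q_Wx|$. All filtrations satisfy the usual conditions.

\subsection{Subspace arrangements}

Let $\cA$ be a finite nonempty set of proper linear subspaces of $V$, with union $H$. We fix real numbers $s_A$ for $A\in\cA$, a positive definite symmetric operator $a$ on $V$, and a connected component $G$ of $V\setminus H$. The closure $D$ of $G$ is a convex polyhedral cone, bounded by hyperplanes that belong to $\cA$, and $D\setminus H=G$. If $\cA$ contains no hyperplane, then $D=V$. Outside $H$ we define
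\begin{equation}\label{generator}
\cL f:=\frac12\tr(a\nabla^2f)+\sum_{A\in\cA}b_A\cdot\nabla f,\qquad b_A(x):=\frac{s_A}{2}\,\frac{Q_Ax}{r_A(x)^2}.
\end{equation}

An \emph{edge} is an intersection of one or more members of $\cA$. For $x\in H$, let $W(x)$ be the smallest edge containing $x$. The \emph{stratum} of an edge $W$ is
\[
W^\circ:=\{x\in D\cap H\mid W(x)=W\}.
\]
We call $W$ \emph{effective} if $\dim(W\cap D)=\dim W$. This is the condition that selects the polar hyperplanes of Koba--Nielsen zeta functions on a polyhedron in \cite{VZ}. It is equivalent to $W^\circ\ne\emptyset$: near a point of $W^\circ$, the cone $D$ is bounded only by hyperplanes containing $W$, and conversely a general point of a full-dimensional $W\cap D$ lies in $W^\circ$. Thus $D$ is the disjoint union of $G$ and the strata of the effective edges.

The \emph{index} of an edge $W$ is
\begin{equation}\label{indexW}
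\delta(W):=\tr(aQ_W)+\sum_{A\supset W}s_A .
\end{equation}
We write $a_-(W)$ and $a_+(W)$ for the minimum and the maximum of $a\theta\cdot\theta$ over the unit vectors $\theta\in W^\perp$. An edge is \emph{critical} if it is effective and $\delta(W)\le0$. Let $\Sigma$ be the set of points of $D$ that lie on a critical edge. An effective edge is \emph{subcritical} if it is contained in no critical edge. The strata of the subcritical edges are disjoint from $\Sigma$, and all other strata are contained in $\Sigma$.

\begin{example}\label{dictionary}
To obtain (\ref{system}), take $V=(\R^d)^N$ with the scalar product $\sum_i\gamma_i\,x^i\cdot y^i$. Let $\cA$ consist of the diagonals $\{x^i=x^j\}$, with the numbers $s_{ij}$, and let $a$ act by $\tau_i$ on the $i$-th factor. We have $D=V$ when $d\ge2$, and we take $D=\{x^1\le\dots\le x^N\}$ when $d=1$.

The effective edges correspond to the nonempty families $\cP$ of disjoint clusters: $W_\cP$ is defined by the equality of the positions within each $S\in\cP$. For a single cluster $S$, the projection onto $W_{\{S\}}$ replaces the positions in $S$ by their barycentre with weights $\gamma_i$. Hence $\tr(aQ_{W_{\{S\}}})$ is the first term of (\ref{indexS}), and
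\[
\delta(W_\cP)=\sum_{S\in\cP}\delta(S).
\]
If $W_\cP$ is critical, then so is some $S\in\cP$. Therefore the maximal critical edges are the $W_{\{S\}}$ with $S$ a minimal critical cluster, and $W_\cP$ is subcritical if and only if no member of $\cP$ contains a critical cluster. If all $\tau_i=1$, then $a_\pm(W)=1$ for every edge.
\end{example}

\subsection{Admissible functions}\label{admissible}

A smooth function $f$ on an open subset of $V$ is \emph{admissible} if $\nabla f(x)\in A$ whenever $A\in\cA$ and $x\in A$. Any smooth function of finitely many admissible functions is admissible. If $f\in C_c^\infty(V)$ is admissible, then
\[
|Q_A\nabla f(x)|=|Q_A(\nabla f(x)-\nabla f(P_Ax))|\le C\,r_A(x),
\]
so each term $b_A\cdot\nabla f$ is bounded. The function $|x|^2$ is admissible, and $\cL|x|^2$ is constant.

A closed ball $\bar B(z,R)$ with $z\in D$ is \emph{adapted} if every member of $\cA$ that meets it contains $z$. All small balls around $z$ are adapted. A nonnegative smooth function of $|x-z|^2$ supported in such a ball is admissible; we call it a \emph{bump}. Composing a finite sum of bumps with a function of one variable, we obtain admissible cutoff functions that equal $1$ near a given compact subset of $D$ and are supported in a given neighbourhood of it.

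Let $z\in W^\circ$. On an adapted ball around $z$, the functions
\[
q(x):=r_W(x)^2,\qquad u(x):=|P_W(x-z)|^2
\]
are admissible, and $q+u=|x-z|^2$. If $A\supset W$, then $b_A\perp W$ and $b_A\cdot x=s_A/2$. Hence $b_A\cdot\nabla q=s_A$ and $b_A\cdot\nabla u=0$. The other $b_A$ are bounded on the ball. Consequently, outside $H$,
\begin{equation}\label{basic}
\begin{gathered}
\cL q=\delta(W)+O(\sqrt q),\qquad \cL u=O(1),\\
\cL\varphi(q)=\varphi'(q)\,\cL q+2q\,\varphi''(q)\,h,
\end{gathered}
\end{equation}
where $h:=aQ_Wx\cdot Q_Wx/q$ lies between $a_-(W)$ and $a_+(W)$. The implied constants do not increase when the ball shrinks. These formulas remain valid when a bounded drift is added to $\cL$. For particles, the first one is the computation that leads to Bessel processes in \cite{Fa} and \cite{FJ}.

\subsection{Weak solutions}

\begin{definition}\label{solution}
A \emph{solution} starting at $x_0\in G$ is a continuous adapted process $(X_t)_{t\ge0}$ in $D$, with $X_0=x_0$, that is constant after the \emph{collapse time}
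\[
\zeta:=\inf\{t\mid X_t\in\Sigma\}
\]
and has the following properties.

\noindent(i) Almost surely, the set $\{t<\zeta\mid X_t\in H\}$ has Lebesgue measure zero.

\noindent(ii) For every admissible $f\in C_c^\infty(V)$, the process
\[
M^f_t:=f(X_{t\wedge\zeta})-\int_0^{t\wedge\zeta}\cL f(X_{t'})\,dt'
\]
is a martingale.
\end{definition}

Applying (ii) to $f^2$, we see that $d\langle M^f\rangle_t=(a\nabla f\cdot\nabla f)(X_t)\,dt$ before $\zeta$. By means of cutoff functions, (ii) applies to any function that is admissible near a compact set, as long as $X$ stays in that set. We will use this without further mention.

Definition \ref{solution} requires continuity at the time $\zeta$. The next lemma shows that this is automatic; for identical Keller--Segel particles, the existence of the limit is proved in \cite{FT}.

\begin{lemma}\label{limit}
Let $X$ be a continuous adapted process in $D\setminus\Sigma$, defined on $[0,\zeta)$ and starting at $x_0\in G$. Suppose that, when $\zeta<\infty$, it leaves every compact subset of $D\setminus\Sigma$ before $\zeta$. Suppose also that {\rm(i)} holds, and that {\rm(ii)} holds up to the exit times of these compact sets for all admissible $f\in C_c^\infty(V\setminus\Sigma)$. Then, almost surely on $\{\zeta<\infty\}$, the limit $X_\zeta:=\lim_{t\uparrow\zeta}X_t$ exists and lies in $\Sigma$. The process that stays at $X_\zeta$ after $\zeta$ is a solution.
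\end{lemma}

\begin{proof}
Using cutoff functions, we see that $M^f$ is a local martingale on $[0,\zeta)$ for every admissible $f$ on $V$. For large $C$, the process $e^{-Ct}(1+|X_t|^2)$ is then a positive local supermartingale. Hence the path is bounded on $[0,\zeta)$ when $\zeta<\infty$.

If $f$ has compact support, then $M^f$ is uniformly bounded on bounded time intervals. So $f(X_t)$ converges as $t\uparrow\zeta$ on $\{\zeta<\infty\}$. For each $k$, cover $D$ by countably many sets $\{f>0\}$, where $f$ is a bump whose support has diameter less than $1/k$. These countably many functions separate the points of $D$, so the path has only one accumulation point at $\zeta$. By hypothesis, this point is not in $D\setminus\Sigma$. Property (ii) follows by bounded convergence.
\end{proof}

\begin{remark}\label{othernotions}
(1) Let $X$ be a weak solution, in the usual sense, of the stochastic equation with generator $\cL$ and normal reflection on $\partial D$, and suppose that it satisfies (i). Then it satisfies (ii) by It\^o's formula, because the gradient of an admissible function is orthogonal to the directions of reflection. Definition \ref{solution} is weaker, since it does not require the drift to be integrable along the path.

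(2) Suppose that $D=V$, that $a$ is the identity and that all $s_A<0$, and put $w:=\prod_Ar_A^{s_A}$. The process of \cite{FT} is associated with the Dirichlet form $\frac12\int|\nabla f|^2w\,dx$ on $V\setminus\Sigma$, where $w$ is locally integrable. Integrate by parts against $\prod_A(r_A^2+\varepsilon^2)^{s_A/2}\le w$ and let $\varepsilon\to0$. This shows that every admissible $f\in C^\infty_c(V\setminus\Sigma)$ lies in the domain of the generator, with image $\cL f$. By Lemma \ref{limit}, that process is a solution for quasi-every starting point in $G$.
\end{remark}

\section{The main results}\label{main}

\begin{proposition}\label{existence}
For every $x_0\in G$ there exists a solution starting at $x_0$.
\end{proposition}

The proof is a compactness argument, in which the repulsive and the attractive terms are handled one after the other. We give it in Subsection \ref{existenceproof}. Until then, $X$ denotes \emph{any} solution.

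\begin{theorem}\label{collapse}
If there is no critical edge, then $\zeta=\infty$. Otherwise $\zeta<\infty$ almost surely, and for an effective edge $W$ we have
\[
\PP(X_\zeta\in W^\circ)>0
\]
if and only if $W$ is critical and maximal, for inclusion, among the critical edges.
\end{theorem}

\begin{theorem}\label{collisions}
Let $W$ be a subcritical edge, and put $\mathcal T_W:=\{t\mid X_t\in W^\circ\}$.

\noindent{\rm(i)} If $\delta(W)\ge2a_+(W)$, then $\mathcal T_W$ is almost surely empty.

\noindent{\rm(ii)} If $\delta(W)<2a_-(W)$, then $\mathcal T_W$ is nonempty with positive probability. Almost surely, every finite $t\le\zeta$ with $X_t\in W\setminus W^\circ$ is the limit of an increasing sequence in $\mathcal T_W$. If there is no critical edge, then $\mathcal T_W$ is almost surely unbounded.

\noindent{\rm(iii)} Suppose that $a_-(W)=a_+(W)=\tau$. Then $W^\circ$ is visited with positive probability if and only if $\delta(W)<2\tau$. In that case, almost surely, every open interval that meets $\mathcal T_W$ meets it in a set of Hausdorff dimension $1-\delta(W)/(2\tau)$.
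\end{theorem}

By Example \ref{dictionary}, these theorems contain the statements made in the introduction. They will follow from Propositions \ref{cascade}, \ref{global} and \ref{radial} below.

\begin{example}
Take $N=3$, $d=2$, $\tau_i=1$ and $s_{ij}=-s<0$. A pair has index $2-s$, and the triple has index $4-3s$. For $s\le2/3$, only binary collisions occur. For $2/3<s<4/3$, there are also triple collisions, on a set of times of dimension $(3s-2)/2$. For $4/3\le s<2$, the three particles collapse together. For $s\ge2$, the triple is still critical, but it is always a pair that collapses.
\end{example}

\begin{example}
Take $N=3$, $d=1$, $\tau_i=1$, $s_{12}=s_{23}=2$ and $s_{13}=-5$. The edge $\{x^1=x^3\}$ has negative index, but it is not effective. The clusters $\{1,2\}$ and $\{2,3\}$ have index $3$, and the triple has index $1$. So there is no collapse, and triple collisions occur on a set of times of dimension $1/2$, although two particles never meet without the third.
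\end{example}

When we magnify the process near a stratum, the distant subspaces produce a small additional drift. We therefore need a slightly larger class of processes.

Let $O\subset V$ be open. For a continuous adapted process $Y$ in $D$ with $Y_0\in O$, let $\xi$ be the first time at which $Y$ meets $\Sigma$ or leaves $O$. We call $Y$ a \emph{local solution in $O$} if it spends zero time in $H$ before $\xi$, and if there is a progressively measurable process $v$ with $|v|\le1$ such that
\[
f(Y_{t\wedge\xi})-\int_0^{t\wedge\xi}\big(\cL f+v_{t'}\cdot\nabla f\big)(Y_{t'})\,dt'
\]
is a martingale for every admissible $f\in C_c^\infty(O)$. We abbreviate the integrand to $\cL_vf$. Let $T\le\xi$ be a stopping time, and condition on an event of $\cF_T$ on which $T<\infty$ and $Y_T\in O$. Then $Y_{T+\cdot}$ is again a local solution in $O$. This remark takes the place of the Markov property.

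\begin{lemma}\label{access}
Let $W$ be an effective edge with $\delta(W)<2a_-(W)$. Let $O$ be an open set such that $O\cap G$ is connected and $O\cap W^\circ\neq\emptyset$. Say that a local solution in $O$ \emph{succeeds} if it visits $(W^\circ\cup\Sigma)\cap O$ at a finite time not later than $\xi$. Then, for every compact $K\subset O\cap D$, there exists $p>0$ such that every local solution in $O$ starting in $K$ succeeds with probability at least $p$.
\end{lemma}

\begin{proof}
Call $z\in O\cap D$ \emph{good} if the conclusion holds with some neighbourhood of $z$ in $D$ in place of $K$. The good points form an open subset of $D$, and the conclusion holds for every compact set of good points. We show that all points are good. All balls below are adapted and contained in $O$.

\smallskip
\noindent{\sc Step 1.} \emph{Let $W'$ be either $W$ or a critical edge. Then every $z\in W'^\circ\cap O$ is good.}

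In both cases $\delta(W')<2a_-(W')$. Choose $\alpha\in(0,1)$ such that $\delta(W')<2(1-\alpha)a_-(W')$. Let $q$ and $u$ be the functions attached to $z$ and $W'$, and put $f:=q^\alpha+u$. By (\ref{basic}),
\[
\cL_vf=\alpha q^{\alpha-1}\big(\delta(W')-2(1-\alpha)h+O(\sqrt q)\big)+O(1).
\]
Hence $\cL_vf\le-1$ on $\bar B(z,R)\setminus H$ for some $R\le1$. Let $Y$ start in this ball, and let $T$ be the first time at which it meets $W'$, $\Sigma$ or the boundary sphere. We stop also when $q\le\eta$, and let $\eta\to0$. By Fatou's lemma, $T$ is finite and
\[
\EE T+\EE f(Y_T)\le\EE f(Y_0).
\]
Now $f\ge q+u=R^2$ on the sphere, and $f(z)=0$. So, if $Y_0$ is close enough to $z$, then $Y_T$ lies on the sphere with probability at most $1/2$. Otherwise $Y_T\in W'^\circ\cup\Sigma\subset W^\circ\cup\Sigma$, and $Y$ succeeds.

\smallskip
\noindent{\sc Step 2.} \emph{Every point of $O\cap G$ is good.}

Let $z$ be good, with $\bar B(z,R)\subset O\cap G$, and choose $\varepsilon<R$ such that $\bar B(z,\varepsilon)$ consists of good points. We use Hopf's barrier $f:=e^{-\lambda|x-z|^2}$. The drift is bounded on the ball, so for large $\lambda$ the function $\cL_vf$ is bounded below by a positive constant on $\{\varepsilon\le|x-z|\le R\}$. Hence a local solution starting in this annulus reaches its boundary in finite time. By optional stopping, it reaches the inner sphere first with probability at least $\EE f(Y_0)-e^{-\lambda R^2}$. Therefore all points of the open ball $B(z,R)$ are good.

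It follows that the set of good points is closed in $O\cap G$, as well as open. It is nonempty by Step 1, because $G$ is dense in $D$. Since $O\cap G$ is connected, the claim follows.

\smallskip
\noindent{\sc Step 3.} \emph{For every effective edge $W'$, all $z\in W'^\circ\cap O$ are good.}

We use descending induction on $\dim W'$. By Step 1, we may assume that $\delta(W')>0$. Put $f:=q-\kappa u$. By (\ref{basic}), we can choose $\kappa\in(0,1]$ and $R$ so small that $\cL_vf\ge\delta(W')/2$ on $\bar B(z,R)\setminus H$. Let $|Y_0-z|\le R/2$, and let $T$ be the first time at which $Y$ meets $\Sigma$ or the boundary sphere. Then $T$ is finite, and
\[
\EE f(Y_T)\ge\EE f(Y_0)\ge-\kappa R^2/4 .
\]
We have $f\le R^2$ on the ball, and $f\le-\kappa R^2/2$ at the points of the sphere where $q\le\kappa R^2/4$. Consequently, with probability at least $\kappa/6$, the point $Y_T$ lies in $\Sigma$ or in the compact set
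\[
K':=\{x\in D\mid |x-z|=R,\ q(x)\ge\kappa R^2/4\}.
\]
The ball is adapted and $K'$ is disjoint from $W'$. So each point of $K'$ lies in $G$ or in the stratum of an edge that strictly contains $W'$. These points are good, by Step 2 and the induction hypothesis. Restarting $Y$ at $T$, we conclude that $z$ is good.
\end{proof}

We will apply the lemma to the following sets. Let $W_1\subsetneq W$ be effective edges. Let $\cA_1:=\{A\in\cA\mid A\supset W_1\}$, let $G_1$ be the component of the complement of $\cA_1$ that contains $G$, and let $D_1$ be its closure. On an adapted ball centred in $W_1^\circ$, the two arrangements have the same cone, the same strata and the same set $\Sigma$. (For an edge containing $W_1$, effectiveness can be checked inside this ball, by convexity.) The objects attached to $\cA_1$ are invariant under positive dilations and under translations by $W_1$. Put
\begin{equation}\label{annulus}
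\begin{aligned}
O_1&:=\{x\in V\mid 1/2<r_{W_1}(x)<2,\ |P_{W_1}x|<1\},\\
K_1&:=\{x\in D_1\cap W_1^\perp\mid |x|=1\}.
\end{aligned}
\end{equation}
By this invariance, $G_1$ is homeomorphic to $W_1\times(0,\infty)\times(G_1\cap K_1)$. Hence $G_1\cap K_1$ is connected, and so is $O_1\cap G_1$. For the same reason, $O_1$ meets the stratum of $W$ in $D_1$. Thus, if $\delta(W)<2a_-(W)$, Lemma \ref{access} applies to $\cA_1$, $O_1$ and $K_1$.

\begin{proposition}\label{cascade}
Let $W_1\subsetneq W$ be effective edges with $\delta(W)<2a_-(W)$. Almost surely, for every finite $t\le\zeta$ with $X_t\in W_1^\circ$ and every $\eta>0$, there exists $t'\in(t-\eta,t)$ with $X_{t'}\in W^\circ$.
\end{proposition}

\begin{proof}
Let $p$ be the constant of Lemma \ref{access} for the sets (\ref{annulus}). Cover $W_1^\circ$ by countably many balls $B(z,R)$, with $z\in W_1^\circ$ and $\bar B(z,2R)$ adapted. Fix one of them, and a rational $t_0>0$. Let $\sigma$ be the first time from $t_0$ on at which $X\notin B(z,R)$. Put $\rho_k:=4^{-k}$, and let $T_k$ be the first time from $t_0$ on at which $r_{W_1}(X)\le\rho_k$.

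Fix a large integer $j$, and let $k\ge j$. On the event that $r_{W_1}(X_{t_0})>\rho_j$ and $T_k<\sigma$, define
\[
Y^{(k)}_t:=\rho_k^{-1}\big(X_{T_k+\rho_k^2t}-P_{W_1}X_{T_k}\big).
\]
This process starts in $K_1$. As long as it is in $O_1$, the process $X$ is in $B(z,2R)$, provided that $j$ is large. The terms of $\cL$ that belong to $\cA_1$ are preserved by the rescaling, and the others give a drift of size $O(\rho_k)$. So, for $j$ large, $Y^{(k)}$ is a local solution in $O_1$ for $\cA_1$. Conditionally on $\cF_{T_k}$, it succeeds with probability at least $p$.

Let $F_k$ be the event that $r_{W_1}(X_{t_0})>\rho_j$, that $T_k<\sigma$, and that none of $Y^{(j)},\dots,Y^{(k-1)}$ succeeds. Since $\rho_{i+1}<\rho_i/2$, the success of $Y^{(i)}$ is decided before $T_{i+1}$. Hence $F_k\in\cF_{T_k}$ and
\[
\PP(F_{k+1})\le(1-p)\,\PP(F_k).
\]
Thus $\bigcap_kF_k$ is a null event. We discard these events for the countably many choices of the ball, of $t_0$ and of $j$.

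Now let $t\le\zeta$ be finite, with $X_t\in W_1^\circ$, and choose one of the balls containing $X_t$. By Definition \ref{solution}(i) and continuity, there is a rational $t_0\in(t-\eta,t)$ such that $X_{t_0}\in G$ and $X$ stays in the ball on $[t_0,t]$. For large $j$ we have $r_{W_1}(X_{t_0})>\rho_j$, and $T_k<t<\sigma$ for all $k\geq j$. So some $Y^{(k)}$ succeeds. This gives a time $t'\in[T_k,T_{k+1})$ with $X_{t'}\in W^\circ\cup\Sigma$. As $t'<\zeta$, we conclude that $X_{t'}\in W^\circ$.
\end{proof}

\begin{proposition}\label{global}
Let $W$ be an effective edge with $\delta(W)<2a_-(W)$.

\noindent{\rm(i)} If $W$ is subcritical, or a maximal critical edge, then $X$ visits $W^\circ$ with positive probability.

\noindent{\rm(ii)} Almost surely, $X$ lies in $W^\circ\cup\Sigma$ at arbitrarily large times.
\end{proposition}

\begin{proof}
(i) Take an adapted ball around some $z\in W^\circ$, and put $O:=G\cup B(z,R)$. Every critical edge that meets the ball contains $W$. Under either hypothesis, we therefore have $\Sigma\cap O\subset W^\circ$. Now apply Lemma \ref{access} with $K=\{x_0\}$.

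(ii) Let $W_0$ be the intersection of all members of $\cA$. It is contained in $D$, so it is effective and $W_0^\circ=W_0$. Suppose first that $W\ne W_0$, and take $W_1=W_0$ in (\ref{annulus}). Then $\cA_1=\cA$, and rescaling creates no additional drift. On the event $\{X_t\in G\}$, put $\rho:=r_{W_0}(X_t)$. The process
\[
t'\mapsto\rho^{-1}(X_{t+\rho^2t'}-P_{W_0}X_t)
\]
is a local solution in $O_1$ that starts in $K_1$.

Let $F$ be the event that $X$ lies in $W^\circ\cup\Sigma$ at some time not earlier than a given $t_0$. For $t\ge t_0$ we get $\PP(F\mid\cF_t)\ge p$ on $\{X_t\in G\}$, and the same bound is trivial on $\{X_t\in\Sigma\}$. By Fubini's theorem, the union of these two events has probability one for almost every $t$. Letting $t\to\infty$ through such values, L\'evy's zero-one law gives $1_F\ge p$ almost surely. Hence $\PP(F)=1$.

Suppose now that $W=W_0$. Then $q=r_{W_0}^2$ satisfies $\cL q=\delta(W_0)$ on all of $G$. With $\alpha$ as in Step 1 above, we have $\cL q^\alpha\le-cq^{\alpha-1}$ for some $c>0$. From $t_0$ until the first visit to $W_0\cup\Sigma$, the process
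\[
q(X_t)^\alpha+c\int_{t_0}^tq(X_{t'})^{\alpha-1}\,dt'
\]
is therefore a positive local supermartingale, and so it is almost surely bounded. If the visit never took place, then $q(X_t)$ would be bounded and the integral would diverge. This is a contradiction.
\end{proof}

\begin{proposition}\label{radial}
Let $W$ be a subcritical edge.

\noindent{\rm(i)} If $\delta(W)\ge2a_+(W)$, then $X$ almost surely never visits $W^\circ$.

\noindent{\rm(ii)} If $a_\pm(W)=\tau$ and $\delta(W)<2\tau$, then the assertion on the dimension in Theorem \ref{collisions}{\rm(iii)} holds.
\end{proposition}

\begin{proof}
Cover $W^\circ$ by the interiors of countably many small adapted balls centred in $W^\circ$. These balls are disjoint from $\Sigma$. For such a ball and a rational $t_0$, consider the event that $X_{t_0}$ lies in the open ball and in $G$, and let $\sigma$ be the next exit time. Every point of $\mathcal T_W$ lies in one of these countably many intervals $(t_0,\sigma)$. On such an interval, $\mathcal T_W$ is the zero set of $Z_t:=q(X_t)$.

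(i) By (\ref{basic}) and the hypothesis, we have on a small ball
\[
\cL(-\log q)=\frac{2h-\delta(W)+O(\sqrt q)}{q}\le\frac{C}{\sqrt q},
\]
\[
\cL\sqrt q=\frac{\delta(W)-h+O(\sqrt q)}{2\sqrt q}\ge\frac{a_+(W)}{4\sqrt q}.
\]
So $f:=-\log q-4C\sqrt q/a_+(W)$ satisfies $\cL f\le0$. It is bounded below on the ball, and it tends to $+\infty$ at $W$. The maximal inequality for supermartingales shows that $Z$ does not vanish on $(t_0,\sigma)$.

(ii) The martingale part of $Z$ has bracket $4\tau Z\,dt$, and $Z>0$ at almost all times. Hence, on $[t_0,\sigma]$,
\[
dZ_t=2\sqrt{\tau Z_t}\,(dB_t+g_t\,dt)+\delta(W)\,dt,
\]
where $B$ is a Brownian motion and $g$ is bounded and progressively measurable. On an enlarged probability space, we continue $Z$ after $\sigma$ by the same equation with $g=0$. We apply Girsanov's theorem and the uniqueness for the squared Bessel equation \cite[Chap.~XI, \S1]{RY}. On bounded intervals, the law of $Z$ is then equivalent to that of a squared Bessel process of dimension $\nu=\delta(W)/\tau\in(0,2)$, run at speed $\tau$. From its first point on, the zero set of that process is the closed range of a stable subordinator of index $1-\nu/2$. Almost surely, such a set has Hausdorff dimension $1-\nu/2$ in every open interval that it meets; see \cite{Be}.
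\end{proof}

\begin{proof}[Proof of Theorems \ref{collapse} and \ref{collisions}]
If there is no critical edge, then $\Sigma=\emptyset$ and $\zeta=\infty$. Suppose that there is one. Every critical edge $W$ satisfies $\delta(W)<2a_-(W)$ and $W^\circ\subset\Sigma$. So Proposition \ref{global}(ii) gives $\zeta<\infty$ almost surely.

The edge $W_1:=W(X_\zeta)$ is contained in a critical edge. If it were strictly contained in a critical edge $W$, then by Proposition \ref{cascade} the process would visit $W^\circ\subset\Sigma$ before $\zeta$, which is impossible. Hence $W_1$ is almost surely a maximal critical edge. Conversely, each such edge occurs with positive probability, by Proposition \ref{global}(i). This proves Theorem \ref{collapse}.

In Theorem \ref{collisions}, part (i) is Proposition \ref{radial}(i). Part (ii) follows from Propositions \ref{cascade} and \ref{global}, since $(W\cap D)\setminus W^\circ$ is the union of the strata of the effective edges $W_1\subsetneq W$. Part (iii) follows from (i), (ii) and Proposition \ref{radial}(ii).
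\end{proof}

\begin{remark}
Theorem \ref{collapse} is complete for every $a$. Theorem \ref{collisions} is complete when $a_-(W)=a_+(W)$. For the system (\ref{system}), this covers all collisions of particles with a common temperature, and all collisions of a single pair. In the remaining cases we do not decide the range $2a_-(W)\le\delta(W)<2a_+(W)$. We also make no claim about uniqueness in law.
\end{remark}

\subsection{Proof of Proposition \ref{existence}}\label{existenceproof}

We consider operators $\cL'$ obtained from $\cL$ by multiplying each $b_A$ by a function with values in $[0,1]$. We say that a continuous process $Y$ in $D$ with $Y_0=x_0$ \emph{solves} $\cL'$ if $f(Y_t)-\int_0^t\cL'f(Y_{t'})\,dt'$ is a martingale on $[0,\infty)$ for every admissible $f\in C_c^\infty(V)$. If $\cL'$ is singular, we also require that $Y$ spends zero time in $H$. We begin with two estimates that are uniform in $\cL'$.

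\smallskip
\noindent{\sc Tightness.} The supermartingale $e^{-Ct}(1+|Y_t|^2)$ shows that, on a bounded time interval, $Y$ stays in a fixed compact set $K$ with probability close to one. For every bump $f$, the drift and the derivative of the bracket of $f(Y)$ are bounded independently of $\cL'$. So the laws of $f(Y)$ are tight. Given $\eta>0$, cover $K$ by finitely many sets $\{f>0\}$, where $f$ is a bump whose support has diameter less than $\eta$. Two points of $K$ at distance at least $\eta$ are then separated, by a fixed positive amount, by one of these bumps. This controls the modulus of continuity of $Y$. Hence the laws of all processes that solve some $\cL'$ are tight in $C([0,\infty),D)$.

\smallskip
\noindent{\sc Occupation times.} Suppose that $\cL'q\ge c>0$ on an adapted ball around $z\in W^\circ$. Let $\chi$ be a bump supported in this ball, with $\chi(z)>0$. Choose $\alpha\in[1/2,1)$ with $2(1-\alpha)a_+(W)\le c/2$, and put $\psi:=(q+\lambda)^\alpha$ for $0<\lambda\le1$. Both $\psi$ and $\nabla\psi$ are bounded on the ball, uniformly in $\lambda$. By the last formula in (\ref{basic}),
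\[
\cL'(\chi\psi)=\chi\,\cL'\psi+\psi\,\cL'\chi+a\nabla\chi\cdot\nabla\psi\ge\frac{\alpha c}{2}\,\chi\,(q+\lambda)^{\alpha-1}-C.
\]
Therefore, if $Y$ solves $\cL'$, then
\begin{equation}\label{occupation}
\EE\int_0^t\chi(Y_{t'})\,\big(q(Y_{t'})+\lambda\big)^{\alpha-1}dt'\le C'(1+t),
\end{equation}
where $C'$ does not depend on $\lambda$, and depends on $\cL'$ only through $c$. The integrand is bounded and continuous, so (\ref{occupation}) passes to weak limits. Letting $\lambda\to0$, we see that any such limit spends zero time in $W\cap\{\chi>0\}$.

\smallskip
We now construct the solution. Let $\cL^{\varepsilon,\eta}$ be the operator with the factors
\[
\frac{r_A^2}{r_A^2+\varepsilon^2}\quad\text{if }s_A<0,\qquad\qquad\frac{r_A^2}{r_A^2+\eta^2}\quad\text{if }s_A\ge0 .
\]
For $\varepsilon,\eta>0$, its drift is bounded and Lipschitz. By Tanaka's theorem \cite{Ta}, the corresponding stochastic equation, with normal reflection in the convex set $D$, has a solution $X^{\varepsilon,\eta}$. At a point $x\in\partial D$, the direction of reflection is a combination of normals to hyperplanes of $\cA$ through $x$. It is thus orthogonal to the gradient of any admissible function, and $X^{\varepsilon,\eta}$ solves $\cL^{\varepsilon,\eta}$.

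First fix $\varepsilon$, and let $X^\varepsilon$ be a weak limit of $X^{\varepsilon,\eta}$ along a sequence $\eta\to0$. Let $W$ be any effective edge and $z\in W^\circ$. Since $r_A^2\le q$ for $A\supset W$, we have near $z$
\[
\cL^{\varepsilon,\eta}q\ge\tr(aQ_W)-C\varepsilon^{-2}q-C\sqrt q .
\]
This is bounded below by a positive constant on a ball that does not depend on $\eta$. Countably many of the resulting sets $\{\chi>0\}$ cover $W^\circ$, so $X^\varepsilon$ spends zero time in $H$. For admissible $f\in C_c^\infty(V)$, the functions $\cL^{\varepsilon,\eta}f$ are uniformly bounded, and they converge to $\cL^{\varepsilon,0}f$ locally uniformly on $G$. By Skorokhod's representation and bounded convergence, $X^\varepsilon$ solves $\cL^{\varepsilon,0}$.

Next let $X$ be a weak limit of $X^\varepsilon$ along a sequence $\varepsilon\to0$. The operator $\cL^{\varepsilon,0}$ differs from $\cL$ only by a weakening of the attractive terms. Hence, near a point of the stratum of a subcritical edge $W$, and outside $H$,
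\[
\cL^{\varepsilon,0}q\ge\delta(W)-C\sqrt q\ge\delta(W)/2,
\]
uniformly in $\varepsilon$. So $X$ spends zero time in $H\setminus\Sigma$. As before, the martingale property passes to the limit, this time for all admissible $f\in C_c^\infty(V\setminus\Sigma)$. We stop $X$ when it first meets $\Sigma$. By Lemma \ref{limit}, the stopped process is a solution. \qed

\section{Applications}\label{applications}

In this section we compute the index (\ref{indexS}) for several models.

\subsection{The results of Fournier and Tardy}

The system studied in \cite{FT} is (\ref{system}) with $d=2$, $\gamma_i=\tau_i=1$ and $s_{ij}=-2\theta/N$. A cluster of size $k$ has index
\[
\delta_k=(k-1)\Big(2-\frac{k\theta}{N}\Big).
\]
Assume, as in their main theorem, that $\theta\ge2$ and $N>3\theta$. The minimal critical clusters are those of size $k_0=\lceil2N/\theta\rceil$. For $3\le k<k_0$, the inequality $\delta_k<2$ is equivalent to
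\[
\frac{2N}{\theta}<k+1+\frac{2}{k-2}.
\]
It holds for $k=k_0-1$, it may hold for $k=k_0-2$, and it fails for all other such $k$. Moreover, $\delta_2<2$. So Theorems \ref{collapse} and \ref{collisions} give the list of collision sizes and the cascade found in \cite{FT}, now for every solution.

They also describe the simultaneous collisions. For instance, if $2(k_0-1)\le N$, then two disjoint clusters of size $k_0-1$ can collide at the same instant if and only if $\delta_{k_0-1}<1$.

\subsection{Unequal masses and several species}

Consider planar particles with masses $m_i$, diffusivities $\mu_i$ and sensitivities $\chi_i$, all positive:
\begin{equation}\label{species}
dX^i_t=\sqrt{2\mu_i}\,dB^i_t-\frac{\chi_i}{2\pi}\sum_{j\ne i}m_j\,\frac{X^i_t-X^j_t}{|X^i_t-X^j_t|^2}\,dt .
\end{equation}
This is (\ref{system}) with $\gamma_i=m_i/\chi_i$, $\tau_i=2\mu_i\gamma_i$ and $s_{ij}=-m_im_j/\pi$. Unless all $\tau_i$ are equal, the drift is not a gradient for the metric defined by the noise, and the system is not reversible. The index is
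\begin{equation}\label{speciesindex}
\delta(S)=4\sum_{i\in S}\mu_i\gamma_i\Big(1-\frac{\gamma_i}{\gamma_S}\Big)-\frac1\pi\sum_{\substack{i,j\in S\\ i<j}}m_im_j .
\end{equation}

\begin{corollary}
Let $\mu_i=\chi_i=1$ in {\rm(\ref{species})}, and put $m_S:=\sum_{i\in S}m_i$. If the total mass is less than $8\pi$, there is no collapse. Otherwise the system collapses almost surely, and the possible collapsing clusters are exactly the minimal clusters with $m_S\ge8\pi$. If all $m_i<8\pi$, the collapsing cluster satisfies
\[
8\pi\le m_S<8\pi+\min_{i\in S}m_i .
\]
\end{corollary}

\begin{proof}
In this case (\ref{speciesindex}) becomes
\[
\delta(S)=\Big(\frac{8}{m_S}-\frac1\pi\Big)\sum_{\substack{i,j\in S\\ i<j}}m_im_j .
\]
So $S$ is critical if and only if $m_S\ge8\pi$, and Theorem \ref{collapse} applies. The last inequality follows by removing the lightest particle from $S$.
\end{proof}

Suppose next that $S$ consists of many light particles of finitely many species, where species $\alpha$ contributes the mass $M_\alpha$. As the individual masses tend to zero, $2\pi\delta(S)$ tends to
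\[
8\pi\sum_\alpha\frac{\mu_\alpha M_\alpha}{\chi_\alpha}-\Big(\sum_\alpha M_\alpha\Big)^2 .
\]
For two species, the zero set of this expression is the parabola in the blow-up criterion of \cite{CEV} for the corresponding partial differential equations.

\subsection{Signed Coulomb particles}

Take $d=2$, $\tau_i=1$ and $s_{ij}=\beta e_ie_j$, where $\beta>0$ and the charges $e_i=\pm1$ are not all equal. A cluster of size $k$ and total charge $e$ has index
\[
2(k-1)+\frac\beta2\,(e^2-k).
\]
If $\beta<2$, all indices are positive, and only the neutral pairs have index less than $2$. So there is no collapse, and all collisions are between two opposite charges. Given $p$ disjoint neutral pairs, they collide at a common instant if and only if
\[
\beta>2-\frac2p,
\]
and the set of such instants then has dimension $1-p(2-\beta)/2$. If $\beta\ge2$, the minimal critical clusters are the neutral pairs, and exactly one of them collapses.

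For every $\beta$, Proposition \ref{cascade} shows that the first collision involves a single neutral pair. This agrees with \cite[Theorem 6.3]{MT}.

\subsection{Particles on a line}

Take $d=1$ and $\tau_i=1$. An interval $S$ has index $|S|-1+\sum_{i<j}s_{ij}$, where the sum runs over the pairs in $S$. If all $s_{ij}\ge0$, only a single pair of neighbours can collide at a given time. The pair $\{i,i+1\}$ collides if and only if $s_{i,i+1}<1$, and it does so on a set of times of dimension $(1-s_{i,i+1})/2$. For equal couplings, these facts are known from \cite{CL} and \cite{HA}. Theorems \ref{collapse} and \ref{collisions} give the full answer for couplings of both signs.

\section{Extension of the main results to rotational and external forces}\label{extension}

The proofs in Section \ref{main} do not use that the drift is a gradient. For each $A\in\cA$, let $J_A$ be a skew-symmetric operator on $A^\perp$, and replace the field $b_A$ in (\ref{generator}) by
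\begin{equation}\label{rotation}
b_A(x):=\Big(\frac{s_A}{2}+J_A\Big)\frac{Q_Ax}{r_A(x)^2}.
\end{equation}
We keep the definition (\ref{indexW}) of the index.

\begin{theorem}
Proposition \ref{existence} and Theorems \ref{collapse} and \ref{collisions} hold for the fields {\rm(\ref{rotation})}. They also hold when a bounded Lipschitz vector field is added to the drift, with two changes: in the presence of a critical edge we assert only that $\PP(\zeta<\infty)>0$, and we omit the assertion that $\mathcal T_W$ is unbounded.
\end{theorem}

\begin{proof}
The boundedness of $\cL f$ and the formulas (\ref{basic}) use only that $b_A\perp A$, that $|b_A|\le C/r_A$ and that $b_A\cdot x=s_A/2$. The rescaling arguments use that $b_A$ is homogeneous of degree $-1$ and invariant under translations by $A$. Subsection \ref{existenceproof} uses in addition that $b_A\,r_A^2/(r_A^2+\varepsilon^2)$ is bounded and Lipschitz. The fields (\ref{rotation}) have all these properties.

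A bounded additional drift is absorbed in the error terms of (\ref{basic}), and it preserves the bound $\cL|x|^2\le C(1+|x|^2)$. In Proposition \ref{cascade}, it contributes $O(\rho_k)$ to the drift of $Y^{(k)}$. Lemma \ref{access} holds, with the same proof, for any fixed bound on $v$, and this gives Proposition \ref{global}(i). Only Proposition \ref{global}(ii) uses invariance at large scales, and it is needed only for the two assertions that we changed.
\end{proof}

\begin{example}
For $d=2$, we may add to the drift of $X^i$ in (\ref{system}) the terms
\[
\frac1{\gamma_i}\sum_{j\ne i}c_{ij}\,\frac{(X^i-X^j)^\perp}{|X^i-X^j|^2},\qquad c_{ij}=c_{ji}\in\R,
\]
where $\perp$ denotes the rotation by a right angle. For $c_{ij}=\gamma_i\gamma_j/(2\pi)$, this is the interaction of point vortices with circulations $\gamma_i$. However strong it is, it does not change the list of collapsing clusters. At equal temperatures, it changes neither the list of collisions nor the dimensions of their sets of times.
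\end{example}

\end{document}
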